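\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\numberwithin{prop}{section}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\del}{\partial}
\newcommand{\delb}{\bar{\partial}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\nabla}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gw}{\omega}
\newcommand{\gU}{\Upsilon}
\newcommand{\vp}{\varphi}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\IP}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
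\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Convergence of pluriclosed flow on Hopf surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every Hopf surface the pluriclosed flow with arbitrary initial data exists for all time and converges to a steady soliton, as conjectured by Streets. On diagonal Hopf surfaces this removes the symmetry and generalized K\"ahler hypotheses from the convergence theorem of Streets and Ustinovskiy. On non-diagonal Hopf surfaces, which carry no soliton, the complex structure jumps in the limit to that of the associated diagonal surface. The convergence is exponential when the eigenvalues of the defining contraction have distinct moduli, and has rate $t^{-1/2}$ when the contraction is a Jordan block.
\end{abstract}


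\maketitle

\section{Introduction}

The pluriclosed flow of Streets and Tian \cite{PCF} evolves a Hermitian metric satisfying $\del\delb\gw=0$ by
\begin{equation}\label{f:PCF}
\del_t\gw=-\rho_B^{1,1},
\end{equation}
where $\rho_B$ is the Ricci form of the Bismut connection. Among compact non-K\"ahler surfaces, only Hopf surfaces can carry a steady soliton for this equation \cite{Ssol}. By Kodaira \cite{Kodaira}, every Hopf surface is finitely covered by a primary one,
\begin{equation}\label{f:Hopf}
M=W/\IP{\gamma},\qquad W=\C^2\setminus\{0\},\qquad \gamma(z_1,z_2)=\bigl(\ga(z_1+\lambda z_2^m),\gb z_2\bigr),
\end{equation}
where $0<|\ga|\le|\gb|<1$, and either $\lambda=0$ and $m=1$, or $\lambda=1$ and $\ga=\gb^m$ with $m\geq 1$. The surface is \emph{diagonal} (class $1$) if $\lambda=0$, and \emph{standard} if in addition $|\ga|=|\gb|$. We write $\gamma_0=\diag(\ga,\gb)$.

Streets \cite{Ssol} found a soliton on each diagonal Hopf surface. Streets and Ustinovskiy \cite{SU} put it in an explicit form $g_{\ga\gb}$, recalled in \S\ref{ss:soliton}, and showed that it is generalized K\"ahler. They also showed that it attracts the solutions which are generalized K\"ahler of odd type and invariant under a three-torus. Uniqueness among generalized K\"ahler solitons is treated in \cite{SU,ASU}. Recently Zhang and Zhou \cite{ZZ} proved uniqueness among all pluriclosed solitons, and ruled out solitons when $\lambda=1$.

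Streets conjectured (\cite{SG} Conjecture 7.6) that on a Hopf surface every solution of \eqref{f:PCF} is immortal and converges to a soliton, with a change of complex structure in the non-diagonal case. Garcia-Fernandez, Jordan and Streets \cite{GJS} proved this on standard Hopf surfaces, where the limit is Bismut-flat. On the remaining Hopf surfaces even long-time existence for general initial data was, to our knowledge, open; the existence theorems of \cite{GJS,FSV,SKahler} concern other backgrounds. We prove the conjecture in all cases.

\begin{thm}\label{t:main}
Let $M$ be a primary Hopf surface, and let $g_0$ be any pluriclosed metric on $M$, scaled so that $\int_\EE\gw_0=-4\pi\log|\gb|$, where $\EE$ is the elliptic curve $\{z_2=0\}$. The solution $g_t$ of pluriclosed flow with initial condition $g_0$ exists on $[0,\infty)$, and there are $L_t\in GL_2(\C)$ such that, as $t\to\infty$,
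\[
L_t^{-1}\gamma L_t\to\gamma_0,\qquad L_t^*g_t\to g_{\ga\gb}\qquad\text{in } C^\infty_{\mathrm{loc}}(W).
\]
Furthermore:
\begin{enumerate}
\item If $|\ga|<|\gb|$, then $L_t=Re^{-t/2}\Id$ for a constant $R>0$, and the convergence is exponential in every $C^k$ norm.
\item If $|\ga|=|\gb|$ and $\lambda=1$, then the errors are $O(t^{-1/2})$ in every $C^k$ norm, and $|L_t^{-1}\gamma L_t-\gamma_0|$ is comparable to $t^{-1/2}$.
\item If $M$ is standard, then $L_t$ is independent of $t$ and commutes with $\gamma$.
\end{enumerate}
\end{thm}

\begin{rmk}
When $M$ is diagonal the maps $L_t$ are automorphisms of $M$, so $g_{\ga\gb}$ is a global attractor modulo automorphisms. This applies in particular to the metric of any solution of generalized K\"ahler-Ricci flow \cite{GKRF}, of odd or even type. Case (3) is the theorem of \cite{GJS}, included for completeness. Since a self-similar solution is isomorphic to its limit, the theorem also recovers the uniqueness and nonexistence results of \cite{ZZ}, which we do not use.
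\end{rmk}

\begin{cor}\label{c:main}
On any Hopf surface, primary or secondary, every solution of pluriclosed flow exists on $[0,\infty)$. Together with the complex structure, it converges in the $C^\infty$ Cheeger-Gromov sense to a steady soliton, which up to scale is a finite quotient of some $(W/\IP{\gamma_0},g_{\ga\gb})$.
\end{cor}

Our starting point is the discovery in \cite{GJS} that \eqref{f:PCF} is a Hermitian-Yang-Mills flow on a holomorphic Courant algebroid. On a surface this bundle factors into two bundles of rank two, and both become trivial on $W$. The use of holomorphic sections as subsolutions and the Calabi-type inequality below come from \cite{SGG,SBI,JS,GJS}; we give the short proofs in our setting. Unless $M$ is standard there is no Bismut-flat metric with which to compare. We replace it by a moving model, built from a solution $\vp$ of the heat equation which increases by one under $\gamma$. The main work is to control $\vp$ modulo dilations and, when $\lambda=1$, to show that the non-diagonal part of $\gamma$ becomes negligible.

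\section{A pair of heat equations}

Throughout we set $a=\log|\ga|$, $b=\log|\gb|$ and $\kappa=b-a$, so that $a\le b<0$ and $\kappa\geq0$. Note that $a=mb$ if $\lambda=1$. The letters $c,C$ denote positive constants independent of time, and $A\asymp B$ means $cB\le A\le CB$.

\subsection{The solitons}\label{ss:soliton}

Following Gauduchon and Ornea \cite{GO}, define a smooth function $\phi$ on $W$ by
\begin{equation}\label{f:phi}
\frac{e^{-2a\phi}|z_1|^2}{|a|}+\frac{e^{-2b\phi}|z_2|^2}{|b|}=1.
\end{equation}
Let $g_{\ga\gb}$ be the $\gamma_0$-invariant metric with K\"ahler form
\begin{equation}\label{f:soliton}
\gw_{\ga\gb}=\ii\ \frac{\frac ba e^{-2a\phi}dz_1\wedge d\bar z_1+\frac ab e^{-2b\phi}dz_2\wedge d\bar z_2}{e^{-2a\phi}|z_1|^2+e^{-2b\phi}|z_2|^2}.
\end{equation}
For $a=b$ this is the Hopf metric $|dz|^2/|z|^2$. In general, let $k$ be the ratio of $e^{-2a\phi}|z_1|^2$ to the denominator of \eqref{f:soliton}. Then \eqref{f:phi} gives
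\[
x:=\tfrac ba\log|z_1|^2-\log|z_2|^2=\tfrac ba\log k-\log(1-k)+\tfrac{a-b}{a}\log\Bigl(\tfrac{k}{|a|}+\tfrac{1-k}{|b|}\Bigr),
\]
so $dk/dx=k(1-k)\bigl((1-\frac ab)k+\frac ab\bigr)$. Hence $g_{\ga\gb}$ is $a/b$ times the soliton constructed in \cite{SU}.

\subsection{Caloric metrics}

Let $\gw=\ii g_{i\bar j}dz_i\wedge d\bar z_j$ solve \eqref{f:PCF} on an open subset of $\C^2$. Norms of forms are taken with respect to $g$. Put $\Box=\del_t-g^{i\bar j}\del_i\del_{\bar j}$, and
\[
e^{2v}=\det g,\qquad T_{ik\bar l}=\del_ig_{k\bar l}-\del_kg_{i\bar l},\qquad \tau=T_{12\bar l}\,d\bar z_l,\qquad \vartheta_i=g^{k\bar l}T_{ik\bar l}.
\]
Thus $\del\gw=\ii\,dz_1\wedge dz_2\wedge\tau$ and $\delb\tau=0$. For a family $h$ of Hermitian metrics on a trivial bundle, with $|\xi|^2=\xi^*h\xi$, write
\[
\gU=h^{-1}\del h,\qquad \N=\del+\gU,\qquad \RR(h)=h^{-1}\del_th-g^{i\bar j}\del_{\bar j}\gU_i,\qquad \DD\xi=\del_t\xi-g^{i\bar j}\N_i\del_{\bar j}\xi.
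\]
We call $h$ \emph{caloric} if $\RR(h)=0$. This condition is preserved by duals, tensor products and holomorphic changes of frame. In rank one, $e^\vp$ is caloric exactly when $\Box\vp=0$.

By \cite{PCF}, equation \eqref{f:PCF} has the two equivalent forms
\begin{equation}\label{f:coords}
\del_tg_{i\bar j}=2\del_i\del_{\bar j}v-\del_{\bar j}\vartheta_i-\del_i\overline{\vartheta_j},\qquad\qquad \RR(g)=e^{-2v}|\tau|^2\Id.
\end{equation}
The second is the equation $\del_tg=-S+Q$ of that paper, in which $Q$ is a multiple of $g$ because the dimension is two. Separating it into trace and trace-free parts, we see that $e^{-v}g$ is caloric and
\begin{equation}\label{f:v}
\Box v=e^{-2v}|\tau|^2.
\end{equation}

\begin{lemma}\label{l:Bochner}
\begin{enumerate}
\item For any family $h$ and any family of sections $\xi$,
\begin{equation}\label{f:Bochner}
\Box|\xi|^2=\IP{\RR(h)\xi,\xi}+2\Re\IP{\DD\xi,\xi}-|\N\xi|^2-|\delb\xi|^2.
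\end{equation}
If $\RR(h)\le0$, then $\Box|\xi|\le|\DD\xi|$ wherever $\xi\neq0$.
\item If $\Box\vp=0$ and $\nu$ is a fixed holomorphic section, then $\DD(\vp\nu)=-g^{i\bar j}\del_{\bar j}\vp\,\N_i\nu$.
\item If $h$ is caloric, then $\Box|\gU|^2\le0$.
\end{enumerate}
\begin{proof}
Formula \eqref{f:Bochner} follows by expanding $\Box|\xi|^2$ and using $\del_{\bar j}\N_i\xi=\N_i\del_{\bar j}\xi+(\del_{\bar j}\gU_i)\xi$. The inequality follows from it and $|\del|\xi|^2|^2\le2|\xi|^2(|\N\xi|^2+|\delb\xi|^2)$. Part (2) is the product rule.

For (3), regard $\gU$ as an endomorphism-valued $(1,0)$-form, using the Chern connection of $g$ on the form index. We have $\del_t\gU_k=\N_k(h^{-1}\del_th)=g^{i\bar j}\N_k\del_{\bar j}\gU_i$. Applying $\delb$ to $\del\gU+\gU\wedge\gU=0$ gives the Bianchi identity $\N_k\del_{\bar j}\gU_i-\N_i\del_{\bar j}\gU_k=-T^p_{ki}\del_{\bar j}\gU_p$. Hence
\[
\DD\gU_k=-g^{i\bar j}T_{ki}^p\del_{\bar j}\gU_p,\qquad |\DD\gU|\le e^{-v}|\tau||\delb\gU|.
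\]
By \eqref{f:coords}, the metric on this tensor bundle has $\RR=-e^{-2v}|\tau|^2\Id$. So \eqref{f:Bochner} gives $\Box|\gU|^2\le-(|\delb\gU|-e^{-v}|\tau||\gU|)^2$.
\end{proof}
\end{lemma}

A metric of rank two and determinant one can be written uniquely as
\begin{equation}\label{f:Iwasawa}
|\xi|_h^2=e^u|\xi_1+q\xi_2|^2+e^{-u}|\xi_2|^2,
\end{equation}
with $u$ real and $q$ complex. Setting $n=\left(\begin{smallmatrix}1&q\\0&1\end{smallmatrix}\right)$, one has $\gU=n^{-1}\left(\begin{smallmatrix}\del u&\del q\\ e^{2u}\del\bar q&-\del u\end{smallmatrix}\right)n$, and likewise for $h^{-1}\del_th$. It follows that $h$ is caloric if and only if
\begin{equation}\label{f:uq}
\Box u=-e^{2u}|\delb q|^2,\qquad \Box q=2g^{i\bar j}\del_iu\,\del_{\bar j}q.
\end{equation}

\subsection{The two metrics of a solution}

Now let $g_t$ be a solution on $M$, lifted to $W$. We denote by $e_1,e_2$ the standard frame of $W\times\C^2$, and by $z$ the tautological section. Put
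\[
\lambda_1=m\lambda,\qquad\lambda_2=\lambda,\qquad A_j=\begin{pmatrix}\ga&\ga\lambda_jz_2^{m-1}\\0&\gb\end{pmatrix},
\]
so that $d\gamma=A_1$ and $\gamma(z)=A_2z$.

\begin{prop}\label{p:pair}
After a constant parabolic rescaling of $g_t$, there are caloric metrics $h_1,h_2$ of determinant one on $W\times\C^2$, and a constant $\zeta\in\C$ with $|\zeta|=1$, such that
\begin{equation}\label{f:pair}
g=\frac{h_1}{|z|^2_{h_2}},\qquad |A_j\xi|^2_{h_j(\gamma z)}=|\ga\gb|\,|\xi|^2_{h_j(z)},\qquad \zeta\,\delb\sigma=\tau\otimes z.
\end{equation}
Here $\sigma$ is the section $h_2$-orthogonal to $z$ with $\det(z,\sigma)=1$.
\begin{proof}
Take $h_1=e^{-v}g$. To construct $h_2$, use a partition of unity on $M$ to find a smooth section $\sigma'$ with
\[
\det(z,\sigma')=1,\qquad \sigma'\circ\gamma=(\ga\gb)^{-1}A_2\sigma'.
\]
Then $\delb\sigma'=\tau'\otimes z$, and $dz_1\wedge dz_2\wedge\tau'$ descends to a $\delb$-closed form on $M$. This form is not $\delb$-exact. Otherwise we could make $\sigma'$ holomorphic by adding a multiple of $z$, and it would extend over the origin, contradicting $\det(z,\sigma')=1$.

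The form $\del\gw_0$ is not $\delb$-exact either. Indeed, if $\del\gw_0=\delb\eta$, then $\gw_0-\eta-\bar\eta$ is closed with positive square, whereas $b_2(M)=0$. Since $h^{2,1}(M)=1$, at time zero we have $\tau=\zeta(\tau'+\delb B_0)$, where $\zeta\neq0$ and $B_0\,dz_1\wedge dz_2$ is invariant. We rescale so that $|\zeta|=1$.

By the first equation in \eqref{f:coords}, $\del_t\tau=\delb\,\del_k(g^{k\bar l}\tau_{\bar l})$, and $\del_k(g^{k\bar l}\tau_{\bar l})\,dz_1\wedge dz_2=-\del\vartheta$ is invariant. Therefore
\[
\sigma=\sigma'+\Bigl(B_0+\bar\zeta\int_0^t\del_k(g^{k\bar l}\tau_{\bar l})\,dt\Bigr)z
\]
transforms like $\sigma'$ and satisfies $\zeta\delb\sigma=\tau\otimes z$. Define $h_2$ by declaring $z$ and $\sigma$ orthogonal, with $|z|^2=e^{-v}$ and $|\sigma|^2=e^v$. Then \eqref{f:pair} holds.

It remains to see that $h_2$ is caloric. Locally write $\sigma=\sigma''+Bz$, with $\sigma''$ holomorphic and independent of $t$. Then $\delb B=\bar\zeta\tau$ and $\del_tB=\del_k(g^{k\bar l}\del_{\bar l}B)$. The cofactor formula for $g^{-1}$ gives
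\[
\del_k(e^{2v}g^{k\bar1})=\tau_{\bar2},\qquad \del_k(e^{2v}g^{k\bar2})=-\tau_{\bar1}.
\]
Thus $\del_k(e^{2v}g^{k\bar l})\del_{\bar l}B=0$, and $\Box B=-2g^{k\bar l}\del_kv\,\del_{\bar l}B$. In the holomorphic frame $(z,\sigma'')$, the metric $h_2$ has the form \eqref{f:Iwasawa} with $u=-v$ and $q=-B$. So this equation and \eqref{f:v} are exactly \eqref{f:uq}.
\end{proof}
\end{prop}

We keep this scaling from now on. The construction is compatible with linear changes of coordinates. If $L\in GL_2(\C)$, then the metrics $|\xi|^2=|\det L|^{-1}|L\xi|^2_{h_j(Lz)}$ form such a pair for $L^*g$, with the same $\zeta$ and with deck transformation $L^{-1}\gamma L$.

\begin{lemma}\label{l:reg}
Suppose that $C^{-1}\le h_1,h_2\le C$ on a parabolic cylinder over a ball compactly contained in $W$. Then, away from the parabolic boundary, all derivatives of $h_1,h_2$ are bounded in terms of $C$ and the cylinder.
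\begin{proof}
The operator $\Box$ is uniformly parabolic. For $h=h_j$ we have $\Box\tr h=-\sum_i|\gU e_i|^2\le-c|\gU|^2$ and $|\del\tr h|\le C|\gU|$. Let $\varrho$ be a cutoff function vanishing near the parabolic boundary, and consider a maximum point of $\varrho^2|\gU|^2+A\tr h$ with $\varrho>0$. There
\[
\varrho^2\del|\gU|^2=-2\varrho|\gU|^2\del\varrho-A\,\del\tr h,
\]
so Lemma \ref{l:Bochner}(3) gives $0\le(C-cA)|\gU|^2+CA|\gU|/\varrho$. For large $A$ this bounds $\varrho|\gU|$ at that point, and hence everywhere.

Now each entry of $h_j$ satisfies $\Box h_j=O(1)$. The Krylov-Safonov estimate makes $h_1,h_2$, and hence $g$, H\"older continuous. The $L^p$ and Schauder estimates \cite{Lieberman} give the rest.
\end{proof}
\end{lemma}

\section{Long-time existence}

\subsection{A moving model}

Choose a smooth real function $\vp_0$ on $W$ with $\vp_0\circ\gamma=\vp_0+1$. Solving a linear equation on $M$ for $\vp-\vp_0$, we obtain $\vp$ with
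\[
\Box\vp=0,\qquad\vp\circ\gamma=\vp+1.
\]
By Lemma \ref{l:Bochner}(3) applied to $e^\vp$, we have $|\del\vp|\le C$. Define
\begin{gather*}
w_1=e^{-a\vp}(z_1-\lambda\vp z_2^m),\qquad w_2=e^{-b\vp}z_2,\qquad \mu=\lambda w_2^{m-1},\qquad s_j=e_2+\lambda_j\vp z_2^{m-1}e_1,\\
P_j=e^{-\kappa\vp}|e_1|^2_{h_j},\qquad N_j=e^{\kappa\vp}|s_j|^2_{h_j},\qquad \chi=e^{-(a+b)\vp}|z|^2_{h_2}.
\end{gather*}
Since $A_je_1=\ga e_1$ and $A_js_j=\gb\,s_j\circ\gamma$, the functions $|w_1|,|w_2|,P_j,N_j,\chi$ all descend to $M$. Note that $w=(w_1,w_2)$ never vanishes.

\begin{lemma}\label{l:basic}
\begin{enumerate}
\item The functions $P_j$, $\chi$ and $|w_2|^2$ satisfy $\Box f\le0$, and hence are bounded.
\item With $D=\diag(m,1)$ one has $|D\xi|_{h_1}\asymp|\xi|_{h_2}$. In particular $P_1\asymp P_2$ and $N_1\asymp N_2$.
\item For any positive function $\psi(t)$,
\begin{equation}\label{f:N}
\Box\bigl(\sqrt{N_2}+\psi|\mu|^2P_2\bigr)\le C\lambda/\psi+\psi'|\mu|^2P_2.
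\end{equation}
\end{enumerate}
\begin{proof}
Each function in (1) is the squared norm of a holomorphic section in a caloric metric. The same is true of $|D|^2$, where $D$ is regarded as a map from $(\C^2,h_2)$ to $(\C^2,h_1)$. This function descends to $M$ because $A_1D=DA_2$, so it is bounded. As $\det h_1=\det h_2=1$ and $Ds_2=s_1$, part (2) follows.

For (3), use the caloric metric $e^{\kappa\vp}h_2$ and the holomorphic section $\nu=\lambda z_2^{m-1}e_1$. Then $|\nu|^2=|\mu|^2P_2$ and $s_2=e_2+\vp\nu$. Lemma \ref{l:Bochner} gives $\Box|\nu|^2=-|\N\nu|^2$ and $\Box\sqrt{N_2}\le C|\N\nu|\le C\lambda/\psi+\psi|\N\nu|^2$.
\end{proof}
\end{lemma}

Next introduce the $(1,0)$-forms
\begin{gather*}
\eta_1=e^{-a\vp}(dz_1-m\lambda\vp z_2^{m-1}dz_2),\qquad\eta_2=e^{-b\vp}dz_2,\\
\theta_1=\eta_1-2aw_1\del\vp,\qquad\theta_2=\eta_2-2bw_2\del\vp,\\
\Xi=bw_2\theta_1-aw_1\theta_2=bw_2\eta_1-aw_1\eta_2=e^{-(a+b)\vp}(bz_2dz_1-az_1dz_2).
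\end{gather*}
By \eqref{f:pair}, the norm of $\xi_1dz_1+\xi_2dz_2$ is $|z|_{h_2}|(\xi_2,-\xi_1)|_{h_1}$. Also $z=(z_1-\lambda\vp z_2^m)e_1+z_2s_2$ and $\det(e_1,s_j)=1$. Therefore
\begin{equation}\label{f:norms}
\begin{gathered}
|\eta_1|^2=\chi N_1,\qquad|\eta_2|^2=\chi P_1,\qquad P_jN_j\geq1,\\
|w_1|^2\le N_2\chi,\qquad|w_2|^2\le P_2\chi,\qquad\chi\le2P_2|w_1|^2+2N_2|w_2|^2.
\end{gathered}
\end{equation}
When $\lambda=1$ we put $y=z_1/z_2^m$, so that $y\circ\gamma=y+1$. In this case Lemma \ref{l:basic}(2) gives
\begin{equation}\label{f:Xi}
\Xi=bw_2^{m+1}dy,\qquad|\Xi|=|b|e^{-(a+b)\vp}|z|_{h_2}|Dz|_{h_1}\asymp\chi.
\end{equation}

Finally, apply Lemma \ref{l:Bochner} to $z_1-\lambda\vp z_2^m$ and $z_2$, with the metrics $e^{-2a\vp}$ and $e^{-2b\vp}$. This yields
\begin{equation}\label{f:w}
\begin{aligned}
\Box|w_1|^2&=-|\theta_1-\mu w_2\del\vp|^2-|\mu w_2\del\vp|^2+2m\Re\bigl(\mu\bar w_1\IP{\theta_2,\del\vp}\bigr),\\
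\del|w_1|^2&=\bar w_1\theta_1-2\Re(\mu w_2\bar w_1)\del\vp,\\
\Box|w_2|^2&=-|\theta_2|^2,\qquad\del|w_2|^2=\bar w_2\theta_2.
\end{aligned}
\end{equation}

Suppose that $N_2$ is bounded on some time interval. Then the frame $(e^{-\kappa\vp/2}e_1,e^{\kappa\vp/2}s_j)$ has bounded $h_j$-norms and determinant one, so its Gram matrix is uniformly equivalent to the identity. Using \eqref{f:norms} and \eqref{f:w}, we get on that interval
\begin{equation}\label{f:model}
\begin{gathered}
\chi\asymp|w|^2,\qquad g\asymp|w|^{-2}(\eta_1\otimes\bar\eta_1+\eta_2\otimes\bar\eta_2),\\
|\theta_i|\le C|w|,\qquad \bigl|\del|w|^2\bigr|+\bigl|\Box|w|^2\bigr|\le C|w|^2.
\end{gathered}
\end{equation}

\begin{prop}\label{p:LTE}
The solution exists on $[0,\infty)$.
\begin{proof}
Suppose that the maximal time $T$ is finite, and allow constants to depend on $T$. By \eqref{f:N} with $\psi=1$, the function $N_2$ is bounded. So \eqref{f:model} and the maximum principle give $|w|\asymp1$.

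Regarded as a function of $z$ and of the number $\vp$, the quantity $|w|$ tends to $\infty$ as $\vp\to+\infty$ and to $0$ as $\vp\to-\infty$, locally uniformly in $z\in W$. Hence $\vp$ is bounded on compact subsets of $W$, and then so are $h_j^{\pm1}$. By Lemma \ref{l:reg}, $g_t$ converges smoothly to a pluriclosed metric as $t\to T$. Short-time existence \cite{PCF} then extends the solution, a contradiction.
\end{proof}
\end{prop}

\subsection{A decay lemma}

When $\lambda=1$, the function $\Im y$ is well defined and pluriharmonic on $M\setminus\EE$. We use it to build a Gaussian barrier.

\begin{lemma}\label{l:escape}
Let $\lambda=1$, let $\Box f\le0$ on $M\times[t_0,\infty)$, and let $\ell\in\R$. Suppose that the set $\{f\geq\ell\}$ does not meet $\EE$, and that $|dy|\asymp1$ on it. Then $\limsup_{t\to\infty}\max_Mf\le\ell$.
\begin{proof}
Put $Y=\Im y$ and $s=t-t_0+1$. Choose $0<c_-\le c_+$ with $c_-\le|\del Y|^2\le c_+$ on $\{f\geq\ell\}$. Let $A=4c_+$, $p=2c_-/A$ and $G=s^{-p}\exp(-Y^2/(As))$. On this set
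\[
\frac{\Box G}{G}=\frac{Y^2}{As^2}\Bigl(1-\frac{4|\del Y|^2}{A}\Bigr)+\frac1s\Bigl(\frac{2|\del Y|^2}{A}-p\Bigr)\geq0.
\]
At time $t_0$ the set is compact in $M\setminus\EE$, so there $f-\ell\le BG$ for some $B>0$. The same inequality holds wherever $f=\ell$. By the maximum principle, $f\le\ell+Bs^{-p}$.
\end{proof}
\end{lemma}

\section{Convergence for $|\ga|<|\gb|$}

In this section $\kappa>0$. In particular $m\geq2$ if $\lambda=1$.

\subsection{Uniform comparison with the model}

Let $r(t)=\max_M|w(\cdot,t)|$.

\begin{lemma}\label{l:Nbound}
One has $N_2\le C$ and $\lambda r(t)\le Ce^{-ct}$. Moreover $r(t')\le Cr(t)$ whenever $t'\geq t$.
\begin{proof}
If $\lambda=0$, then $\sqrt{N_2}$ and $|w|^2$ are subsolutions, and the claims are clear. Let $\lambda=1$. For any $\ell>0$, on the set $\{|w_2|^2\geq\ell\}$ we have $|w_2|\asymp\chi\asymp1$, by Lemma \ref{l:basic} and \eqref{f:norms}. Hence $|dy|\asymp1$ there by \eqref{f:Xi}. Lemma \ref{l:escape} shows that $\max|w_2|\to0$.

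Fix a small $\delta\in(0,1)$, to be determined. Choose $t_0$ so that $|w_2|^2\le\delta$ for $t\geq t_0$. Then choose $K\geq1$ so that $|w_1|^2\le K\delta$ and $N_2\le K/4$ at time $t_0$. Until the last sentence of the proof, constants are independent of $\delta,t_0,K$. Put
\[
\Psi=K^{-1}|w_1|^2+|w_2|^2,\qquad\Theta=K^{-1}|\theta_1|^2+|\theta_2|^2,
\]
and consider an interval $[t_0,T]$ on which $N_2\le K$.

By \eqref{f:norms}, $\Psi\le C\chi$ on this interval. So \eqref{f:Xi} and the Cauchy-Schwarz inequality give
\[
c\Psi^2\le|\Xi|^2=|bw_2\theta_1-aw_1\theta_2|^2\le a^2K\Psi\Theta,
\]
that is, $\Theta\geq c\Psi/K$. Since $|\mu|^2\le|w_2|^2\le\delta$, it follows from \eqref{f:w} that, for small $\delta$,
\[
\Box\Psi\le-\tfrac12\Theta+CK^{-2}|\mu|^2|w_1|^2\le-\frac{c-C\delta}{K}\Psi\le-\frac{c_1}{K}\Psi.
\]
Thus $\Psi\le2\delta e^{-c_1(t-t_0)/K}$, and so $|\mu|^2P_2\le C\delta e^{-c_1(t-t_0)/K}$.

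Now apply \eqref{f:N} with $\psi=\sqrt{K/\delta}\,e^{c_1(t-t_0)/(2K)}$. Its right hand side is at most $C\sqrt{\delta/K}\,e^{-c_1(t-t_0)/(2K)}$, and $\psi|\mu|^2P_2\le C\sqrt{\delta K}$ at time $t_0$. Hence
\[
\sqrt{N_2}\le\tfrac12\sqrt K+C\sqrt{\delta K}\le\tfrac34\sqrt K\qquad\text{on }[t_0,T],
\]
provided $\delta$ is small. By continuity, $N_2\le K$ for all $t\geq t_0$. So $\max\Psi$ is nonincreasing for $t\geq t_0$ and decays exponentially, which proves the lemma.
\end{proof}
\end{lemma}

In particular \eqref{f:model} now holds on $[0,\infty)$. The next estimate prevents the surface from developing a long neck.

\begin{prop}\label{p:osc}
One has $|w|\geq c\,r(t)$ on $M\times[0,\infty)$.
\begin{proof}
We first show that there are $\epsilon>0$ and $t_1$ such that, for $t\geq t_1$,
\begin{equation}\label{f:cap}
|w_1|\le\epsilon|w_2|\quad\Longrightarrow\quad|w|\geq c\,r(t).
\end{equation}
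Fix a large time $t$. By \eqref{f:model}, $|w|$ changes by a bounded factor along any path of bounded length.

Let $\TT\subset M$ be the torus $\{z_2\ne0,\ z_1=\lambda b^{-1}z_2^m\log|z_2|\}$. It is the zero set of
\[
\hat w_1=e^{-a\vp}\bigl(z_1-\lambda b^{-1}z_2^m\log|z_2|\bigr)=w_1-\lambda b^{-1}w_2^m\log|w_2|.
\]
By Lemma \ref{l:Nbound}, $|\hat w_1-w_1|=o(|w_2|)$ uniformly as $t\to\infty$. We have $\eta_2=w_2\,d\log z_2$. Along $\TT$, the form $\eta_1$ vanishes if $\lambda=0$, and equals $b^{-1}w_2^m\,d\log|z_2|+mw_1\,d\log z_2$ if $\lambda=1$. So $g\le C|d\log z_2|^2$ on $\TT$, and $\TT$ has bounded diameter. Therefore $|w_2|\asymp|w|\asymp\ell$ on $\TT$, where $\ell=\max_\TT|w|$.

By \eqref{f:model}, $|\del_1|_g\le Ce^{-a\vp}/|w_2|=Ce^{\kappa\vp}/|z_2|$. Since $|\del\vp|\le C$, the function $e^{-\kappa\vp}$ on $W$ is Lipschitz in the variable $z_1$, with constant $C/|z_2|$. Given $p$ with $z_2(p)\neq0$, let $p^*$ be the point over $\TT$ with the same second coordinate. Multiplying the Lipschitz inequality for $p$ and $p^*$ by $e^{\kappa\vp(p)}$, we obtain
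\[
\left|\,\Bigl|\frac{w_2(p)}{w_2(p^*)}\Bigr|^{\kappa/|b|}-1\right|\le C\,\frac{|\hat w_1(p)|}{|w_2(p)|}.
\]
This has two consequences. First, if $\epsilon$ is small and $t$ is large, then $|w|\geq c\ell$ wherever $|w_1|\le\epsilon|w_2|$. Second, for any $\epsilon'>0$ we have $|w|\le C(\epsilon')\ell$ wherever $|w_2|\geq\epsilon'|w|$.

Now $dw_2=\eta_2-bw_2\,d\vp$ and $|\eta_2|\asymp|w|$. So for small $\epsilon'$, the gradient of $|w_2|/|w|$ is bounded below on $\{0<|w_2|<\epsilon'|w|\}$. Following this gradient, we see that every point of $M$ lies within bounded distance of $\{|w_2|\geq\epsilon'|w|\}$. Hence $r(t)\le C\ell$, and \eqref{f:cap} follows.

Fix $T\geq t_1$, and consider the region $\{|w_1|\geq\epsilon|w_2|\}$ in $M\times[t_1,T]$. There \eqref{f:w} and \eqref{f:model} give
\[
\bigl|\Box\log|w_1|^2\bigr|\le C|\mu|\le Ce^{-ct}.
\]
The parabolic boundary of this region consists of points with $t=t_1$ or $|w_1|=\epsilon|w_2|$. At such points $|w_1|\geq c\,r(t)\geq c\,r(T)$, by \eqref{f:cap} and Lemma \ref{l:Nbound}. The minimum principle gives $|w_1|\geq c\,r(T)$ throughout the region. Together with \eqref{f:cap}, this proves the proposition.
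\end{proof}
\end{prop}

\subsection{Exponential convergence}

For large $T$, pull everything back by $z\mapsto r(T)z$. We call the result the \emph{$T$-coordinates}. In them $w$ is replaced by $w/r(T)$, and $\lambda$ by $\lambda_T=\lambda r(T)^{m-1}=O(e^{-cT})$. By Proposition \ref{p:osc} and \eqref{f:model}, $|w|\asymp r(T)$ for $|t-T|\le2$.

As in Proposition \ref{p:LTE}, it follows that in the $T$-coordinates $\vp$, $h_j^{\pm1}$ and all their derivatives are bounded on compact subsets of $W$, for $|t-T|\le1$ and uniformly in $T$. Moreover a fixed compact subset of $W$ surjects onto $M$. So the Krylov-Safonov Harnack inequality holds on $M\times[T,T+1]$ with uniform constants, and we obtain:
\begin{equation}\label{f:Harnack}
|\Box f|\le C|\del f|+Ce^{-ct}\quad\Longrightarrow\quad f\text{ converges exponentially to a constant.}
\end{equation}
Indeed, the Harnack inequality gives $\osc f(T+1)\le(1-c)\osc f(T)+Ce^{-cT}$, and $\max f$, $\min f$ are monotone up to exponentially small errors.

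\begin{lemma}\label{l:diag}
After adding a constant to $\vp$, there is $\rho>0$ such that, in the $T$-coordinates,
\begin{equation}\label{f:diag}
h_1=\diag(\rho e^{\kappa\vp},\rho^{-1}e^{-\kappa\vp})+O(e^{-cT}),\qquad h_2=\diag(e^{\kappa\vp},e^{-\kappa\vp})+O(e^{-cT})
\end{equation}
at time $T$, in every $C^k$ norm on compact subsets of $W$.
\begin{proof}
Write $h_j$ in the form \eqref{f:Iwasawa}. By \eqref{f:pair},
\begin{equation}\label{f:equiv}
u\circ\gamma=u+\kappa,\qquad\gb\,q\circ\gamma=\ga(q-\lambda_jz_2^{m-1}).
\end{equation}
Hence $\tilde q=q+\lambda_j\vp z_2^{m-1}$ satisfies $\tilde q\circ\gamma=(\ga/\gb)\tilde q$, and $e^u|\tilde q|$ descends to $M$. Let $B(t)=\max_Me^u|\tilde q|$.

Regard $\tilde q$ as a section of the trivial line bundle with metric $e^{2u}$. By \eqref{f:uq}, this metric has $\RR\le0$, and $\DD q=0$. So by Lemma \ref{l:Bochner}(2), $\DD\tilde q=O(\lambda_T)$ in the $T$-coordinates, with all derivatives. In particular $B(t)\le B(T)+C\lambda_T$ on $[T,T+1]$. We claim that for large $T$,
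\begin{equation}\label{f:contract}
B(T+1)\le(1-c)B(T)+C\lambda_T.
\end{equation}

If not, there are $T_n\to\infty$ with $B(T_n+1)>(1-\frac1n)B(T_n)+n\lambda_{T_n}$. In the $T_n$-coordinates, with time translated by $T_n$, a subsequence of the solutions and of the sections $\tilde q/B(T_n+1)$ converges smoothly on $W\times(0,1]$. The limit section $q_\infty$ satisfies $\DD q_\infty=0$ and $q_\infty\circ\gamma_0=(\ga/\gb)q_\infty$. Also $e^u|q_\infty|\le1$, with equality somewhere at time $1$. By \eqref{f:Bochner} and the strong maximum principle, $e^u|q_\infty|\equiv1$ and $\delb q_\infty=0$. So $q_\infty$ extends holomorphically to $\C^2$, and it vanishes at the origin because $\ga\neq\gb$. It has no other zeros, which is impossible. This proves \eqref{f:contract}.

Thus $B$ decays exponentially. In the $T$-coordinates we get $q=O(e^{-cT})$, and by interpolation the same holds for its derivatives, with a smaller $c$. Now \eqref{f:uq} gives $\Box\log P_j=-e^{2u}|\delb q|^2=O(e^{-ct})$. By \eqref{f:Harnack}, $P_j=e^{u-\kappa\vp}$ converges exponentially to a positive constant. Since $\vp_0$ was arbitrary, we may add a constant to it so that $P_2\to1$. The lemma follows with $\rho=\lim P_1$, again by interpolation.
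\end{proof}
\end{lemma}

\begin{lemma}\label{l:rho}
One has $\rho=b/a$.
\begin{proof}
Pass to a subsequential limit of the time $T$ data in the $T$-coordinates. In the limit $\lambda=0$, $|w|\asymp1$, and \eqref{f:diag} holds without error terms. Put $k=|w_1|^2/|w|^2$. On $\{z_1z_2\neq0\}$ the metric is diagonal, and
\[
g_{1\bar1}=\frac{\rho k}{|z_1|^2},\qquad\sigma=\Bigl(-\frac{1-k}{z_2},\frac{k}{z_1}\Bigr),\qquad\delb\sigma=\frac{\delb k}{z_1z_2}\otimes z.
\]
Since $\tau_{\bar1}=-\del_2g_{1\bar1}$, the last equation of \eqref{f:pair} gives $\zeta\bar z_1\del_{\bar1}k+\rho z_2\del_2k=0$. As $k$ is real, it is therefore constant along each surface
\[
\C\ni s\mapsto\bigl(z_1e^{\bar\zeta\bar s},z_2e^{\rho s}\bigr).
\]
Because $|w|\asymp1$, the function $b\log|w_1|-a\log|w_2|=b\log|z_1|-a\log|z_2|$ is bounded along such a surface. But it changes by $\Re((b\zeta-a\rho)s)$. Hence $b\zeta=a\rho$, so $\zeta=1$ and $\rho=b/a$.
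\end{proof}
\end{lemma}

\begin{prop}\label{p:conv1}
There is $R>0$ such that, with $L_t=Re^{-t/2}\Id$, we have $L_t^{-1}\gamma L_t\to\gamma_0$ and $L_t^*g_t\to g_{\ga\gb}$ exponentially in every $C^k$ norm on compact subsets of $W$.
\begin{proof}
Put
\[
\Phi=\frac{|w_1|^2}{|a|}+\frac{|w_2|^2}{|b|},\qquad\Pi=\frac{\bar w_1\theta_1}{|a|}+\frac{\bar w_2\theta_2}{|b|},\qquad\Omega=w_2\theta_1-w_1\theta_2.
\]
By \eqref{f:w} and \eqref{f:model}, up to errors $O(e^{-ct})\Phi$ we have $\del\Phi=\Pi$ and $\Box\Phi=-|\theta_1|^2/|a|-|\theta_2|^2/|b|$. Direct expansion gives the identities
\[
\Phi\Bigl(\frac{|\theta_1|^2}{|a|}+\frac{|\theta_2|^2}{|b|}\Bigr)=|\Pi|^2+\frac{|\Omega|^2}{ab},\qquad|w|^2\Omega=\kappa w_1w_2\Pi-\Phi\,\Xi.
\]
The first identity yields
\[
\Box\log\Phi=-\frac{|\Omega|^2}{ab\,\Phi^2}+O(e^{-ct}).
\]

By Lemmas \ref{l:diag} and \ref{l:rho}, up to errors $O(e^{-ct})|w|^2$ the forms $\eta_1,\eta_2$ are orthogonal, with $|\eta_1|^2=\frac ab|w|^2$ and $|\eta_2|^2=\frac ba|w|^2$. Hence
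\[
|\Xi|^2=|bw_2\eta_1-aw_1\eta_2|^2=ab|w|^4\bigl(1+O(e^{-ct})\bigr).
\]
Since $|\del\log\Phi|\le C$, the second identity now gives $|\Omega|^2/(ab\,\Phi^2)=1+O(|\del\log\Phi|)+O(e^{-ct})$. Thus $f=t+\log\Phi$ satisfies the hypothesis of \eqref{f:Harnack}, and for some $R>0$,
\[
\Phi=R^2e^{-t}\bigl(1+O(e^{-ct})\bigr).
\]

After pulling back by $L_t$, this says that $\vp$ solves \eqref{f:phi} up to an error $O(e^{-ct})$ on compact sets. So $\vp=\phi+O(e^{-ct})$. Since $r(t)\asymp e^{-t/2}$, the uniform derivative bounds apply in these coordinates, and interpolation gives exponential decay of $\vp-\phi$ in every $C^k$ norm. Substituting \eqref{f:diag} into $g=h_1/|z|^2_{h_2}$ gives \eqref{f:soliton} in the limit. The claim about $\gamma$ is immediate.
\end{proof}
\end{prop}

\section{Convergence for $|\ga|=|\gb|$}

In this section $\kappa=0$ and $m=1$. Thus $\gamma$ is linear, and $h_1\asymp h_2$ by Lemma \ref{l:basic}. The matrices $A_j$ are constant, so the norms of $\gU_{(j)}=h_j^{-1}\del h_j$ descend to $M$. By Lemma \ref{l:Bochner}(3),
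\[
U(t)=\max_j\max_M|\gU_{(j)}|
\]
is nonincreasing. We write $h_2$ in the form \eqref{f:Iwasawa}, and set $\epsilon(t)=\max_Me^u=\max_MP_2$, which is also nonincreasing.

\begin{lemma}\label{l:local}
Let $T\geq1$. Suppose that, after a linear change of coordinates, $|p|\asymp1$ and $h_2(p,T)$ lies in a fixed compact set. Then $h_j^{\pm1}$ and all their derivatives are uniformly bounded on $B_\delta(p)\times[T-\delta,T]$, for a uniform $\delta>0$.
\begin{proof}
Let $[t_1,T]\subset[T-1,T]$ be the largest interval on which $h_2(p,t)$ stays within distance one of $h_2(p,T)$ in $SL_2(\C)/SU(2)$. We have $|\gU_{(j)}|\le C$ and $g\asymp h_2/|z|^2_{h_2}$. Integrating along rays, at these times $h_j^{\pm1}$ and their first spatial derivatives are bounded on a ball about $p$ of fixed radius. So each entry satisfies $\Box h_2=O(1)$ there.

Compare the real and imaginary parts of the entries of $h_2-h_2(p,t_1)$ with the barriers
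\[
\pm\bigl(s+C_1s^{-1}|z-p|^2+C_2s^{-1}(t-t_1)\bigr),\qquad s=\sqrt{T-t_1},
\]
where $C_2\gg C_1\gg1$. We obtain $|h_2(p,T)-h_2(p,t_1)|\le C\sqrt{T-t_1}$. Hence $T-t_1\geq c$, and Lemma \ref{l:reg} applies.
\end{proof}
\end{lemma}

\begin{lemma}\label{l:eps}
If $\lambda=1$, then $\epsilon(t)\to0$.
\begin{proof}
Suppose instead that $\max u$ decreases to a finite limit $u_\infty$. We claim that there are $\delta>0$ and $t_0$ such that
\begin{equation}\label{f:away}
|z_2|\geq\delta|z|_{h_2}\qquad\text{on }\{u\geq u_\infty-\delta,\ t\geq t_0\}.
\end{equation}
If not, there are $(p_n,t_n)$ with $t_n\to\infty$, along which $u\to u_\infty$ and $|z_2|/|z|_{h_2}\to0$. The maps $z\mapsto c_1(z_1+c_2z_2,z_2)$, with $c_1\in\C^\times$ and $c_2\in\C$, commute with $\gamma$. They preserve $u$ and $|z_2|/|z|_{h_2}$, and add $c_2$ to $q$. Using them we arrange $q(p_n,t_n)=0$ and $|p_n|=1$. Then $h_2(p_n,t_n)$ is bounded, and a subsequence of $p_n$ converges to a point $p$ of the axis $\{z_2=0\}$.

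The radial vector field has bounded $g$-norm. So $h_2(\cdot,t_n)$ is uniformly bounded on the annulus $\{z_2=0,\ |\ga|\le|z_1|\le1\}$. By Lemma \ref{l:local}, after translating time by $t_n$, a subsequence converges smoothly on a neighborhood of this annulus, for a short time interval ending at $0$. In the limit $u\le u_\infty$, with equality at $(p,0)$. By \eqref{f:uq} and the strong maximum principle, $u$ is constant and $q$ is holomorphic. Hence $q$ has the same mean over the two boundary circles of the annulus. This contradicts $q\circ\gamma=q-1$, which is \eqref{f:equiv}, and proves \eqref{f:away}.

By \eqref{f:Xi}, $|dy|\asymp|z|^2_{h_2}/|z_2|^2$. This is at least $e^{-u}\geq c$, and it is bounded above on the set in \eqref{f:away}. Lemma \ref{l:escape} now gives $u_\infty\le u_\infty-\delta$, a contradiction.
\end{proof}
\end{lemma}

\begin{lemma}\label{l:U}
One has $U(t)\to0$. If $\lambda=1$, then for all $T\geq0$ and $K\geq1$,
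\begin{equation}\label{f:U}
U(T+K)\le C\bigl(\epsilon(T)+K^{-1}\max_MN_2(\cdot,T)\bigr).
\end{equation}
\begin{proof}
Fix $j$, and drop it from the notation. If $\lambda=0$, then $\tr h=P+N$ is bounded and $\Box\tr h\le-c|\gU|^2$. The maximum principle applied to $t|\gU|^2+C\tr h$ gives $U^2\le C/t$.

Let $\lambda=1$, so that $s=e_2+\vp e_1$. Since $\N s=\gU s+\del\vp\,e_1$ and $\delb s=\delb\vp\,e_1$, we have $|\N s|^2+|\delb s|^2\geq\frac12|\gU s|^2$. Also $|\DD s|\le C|\gU e_1|$. So by \eqref{f:Bochner}, the function $F=|s|^2+K|e_1|^2$ satisfies
\[
\Box F\le-\tfrac12\bigl(|\gU s|^2+K|\gU e_1|^2\bigr)+\frac CKF\le-\frac{K}{2F}|\gU|^2+\frac CKF.
\]
The second inequality holds because the Gram matrix of $(s,\sqrt Ke_1)$ has trace $F$ and determinant $K$.

On $[T,T+K]$ we therefore have $F\le\bar F:=C(K\epsilon(T)+\max N_2(\cdot,T))$, and
\[
\Box\Bigl((t-T)|\gU|^2+\frac{2\bar F}{K}F\Bigr)\le\frac{C\bar F^2}{K^2}.
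\]
Thus $K|\gU|^2\le C\bar F^2/K$ at time $T+K$, which is \eqref{f:U}. Letting $K\to\infty$ and then $T\to\infty$, Lemma \ref{l:eps} gives $U\to0$.
\end{proof}
\end{lemma}

\begin{prop}\label{p:conv2}
There are upper triangular maps $L_t$ for which the conclusions of Theorem \ref{t:main} hold, in cases (2) and (3).
\begin{proof}
For each $T$ let
\[
L_T=\begin{pmatrix}1&-qe^u\\0&e^u\end{pmatrix},\qquad\text{so that}\qquad L_T^{-1}\gamma L_T=\begin{pmatrix}\ga&\lambda\ga e^u\\0&\gb\end{pmatrix}\quad\text{if }\ga=\gb,
\]
where $u$ and $q$ are evaluated at the point $(e_1,T)$. After pulling back by $L_T$ we have $h_2(e_1,T)=\Id$. Put $H=h_1(e_1,T)$, which is bounded.

Since $U\to0$, integration along paths gives $h_1=H+O(U(T))$ and $h_2=\Id+O(U(T))$ at time $T$, on any compact subset of $W$. By Lemma \ref{l:local}, all derivatives are bounded on a short preceding time interval. The first spatial derivatives of $h_j$ solve a homogeneous linear parabolic system with uniformly smooth coefficients. So by the Schauder estimates, the errors are $O(U(T-1))$ in every $C^k$ norm. Up to such errors,
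\[
\tau_{\bar l}=\frac{\bar z_2H_{1\bar l}-\bar z_1H_{2\bar l}}{|z|^4},\qquad\delb\sigma=\frac{\bar z_2\,d\bar z_1-\bar z_1\,d\bar z_2}{|z|^4}\otimes z.
\]
The last equation of \eqref{f:pair} now gives $H=\zeta\Id+O(U(T-1))$. As $H>0$, we get $\zeta=1$, and
\begin{equation}\label{f:Hopflimit}
L_T^*g_T=g_{\ga\gb}+O(U(T-1))\qquad\text{in every }C^k\text{ norm on compact sets.}
\end{equation}

Suppose $\lambda=0$, and return to the original coordinates, in which $h_2$ is bounded. Its oscillation on compact sets tends to zero. Its diagonal entries are subsolutions on $M$, so they converge to constants. If $\ga=\gb$, the same applies to $|\xi|^2_{h_2}$ for every constant $\xi$. If $\ga\neq\gb$, then $q\circ\gamma=(\ga/\gb)q$ forces $q\to0$. In either case $L_T$ converges to a map commuting with $\gamma$, and we may replace $L_T$ by this limit. This proves case (3).

Suppose $\lambda=1$. By Lemma \ref{l:eps}, $L_T^{-1}\gamma L_T\to\gamma_0$. Hence $(M,g_t)$ has uniformly bounded geometry and diameter, and $e^u\asymp\epsilon(t)$ on $M$. It remains to find the rate. In the original coordinates, $dq$ is a closed form on $M$ with period $-1$. The form $\del\gw$ is closed, so
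\[
\int_M\delb q\wedge\del\gw=\int_Mdq\wedge\del\gw=\pm\int_{S^3}\del\gw.
\]
By \eqref{f:Hopflimit}, the last integral tends to its value for the Hopf metric, which is nonzero. Thus $\int_M|\delb q|^2dV\geq c$ for large $t$.

The heat kernel of $\Box$ on $M$ has a uniform positive lower bound for elapsed times in $[\frac12,1]$. So Duhamel's formula for the first equation of \eqref{f:uq} gives
\[
\log\epsilon(T+1)\le\log\epsilon(T)-c\,\epsilon(T+1)^2.
\]
Hence $\epsilon(T+1)^{-2}\geq\epsilon(T)^{-2}+c$, and $\epsilon\le Ct^{-1/2}$. Applying \eqref{f:N} with $\psi=(1+t)^{3/4}$ then gives $N_2\le Ct^{1/2}$ for $t\geq1$. Now \eqref{f:U} with $K=T$ yields $U\le Ct^{-1/2}$, while $P_2N_2\geq1$ yields $\epsilon\geq ct^{-1/2}$. With \eqref{f:Hopflimit}, this proves case (2).
\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}]
Existence is Proposition \ref{p:LTE}, and convergence is contained in Propositions \ref{p:conv1} and \ref{p:conv2}. These were proved in the scaling of Proposition \ref{p:pair}, which we must identify. Since $\rho_B$ is closed and $b_2(M)=0$, the integral $\int_\EE\gw_t$ is constant in time. The maps $L_t$ preserve the axis $\{z_2=0\}$. So this integral equals $\int_\EE\gw_{\ga\gb}$, which is $4\pi|b|$ by \eqref{f:soliton}. This is the scaling in the statement.
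\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Write the surface as $W/\Gamma$. By \cite{Kodaira}, $\Gamma$ has a subgroup $\IP{\gamma}$ of finite index, with $\gamma$ as in \eqref{f:Hopf}. Replacing $\gamma$ by a power and rescaling $z_1$, we may assume that this subgroup is normal. It is then central, since a contraction is not conjugate to its inverse. The solution lifts to $W/\IP{\gamma}$ and remains $\Gamma$-invariant by uniqueness, so it is immortal.

Each $F\in\Gamma$ extends to an automorphism of $\C^2$ fixing the origin, and $L_t^{-1}FL_t$ converges. In case (1) of Theorem \ref{t:main} the limit is $dF_0$. In case (2), $F$ commutes with a Jordan block, so it has the form $c_1(z_1+c_2z_2,z_2)$ \cite{Namba}, and the limit is $c_1\Id$. In case (3) there is nothing to prove.

Thus the compact Hermitian manifolds $(W/\IP{L_t^{-1}\gamma L_t},L_t^*g_t)$ converge smoothly to a multiple of $(W/\IP{\gamma_0},g_{\ga\gb})$, together with the free isometric actions of the finite group $\Gamma/\IP{\gamma}$. The limit action is free. Otherwise, for large $t$, some nontrivial cyclic subgroup would have an arbitrarily small orbit, and would fix its center of mass. Passing to quotients finishes the proof.
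\end{proof}

\end{document}
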